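\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prob}[thm]{PROBLEM}
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{quest}[thm]{QUESTION}

\newcommand{\G}{\Gamma}
\newcommand{\mC}{{\mathbb C}}
\newcommand{\mD}{{\mathbb D}}
\newcommand{\mK}{{\mathbb K}}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\wtG}{{\widetilde G}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Diff}{\operatorname{Diff}}

\begin{document}

\title{Growth of groups of smooth diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\it Mathematics Subject Classification}. Primary 37C85, 20F69; Secondary 20E08, 57R30}


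\maketitle

\section{Introduction}\label{sec-intro}

The \emph{growth function} $v_{\G,S}(R)$ of a group $\G$ with finite generating set $S$ counts the elements of $\G$ which are products of at most $R$ elements of $S\cup S^{-1}$. It is submultiplicative, so there is a \emph{growth rate}
\begin{equation}\label{eq-rate}
\omega(\G,S)=\lim_{R\to\infty}v_{\G,S}(R)^{1/R}=\inf_{R\geq 1}\,v_{\G,S}(R)^{1/R}.
\end{equation}
The group has \emph{exponential growth} if $\omega(\G,S)>1$, a condition independent of $S$. The exponential growth is \emph{uniform} if $\inf_S\omega(\G,S)>1$. The group has \emph{intermediate growth} if $\omega(\G,S)=1$ but $v_{\G,S}$ is not bounded by a polynomial.

A finitely generated linear group in characteristic zero has either polynomial or uniform exponential growth. Intermediate growth is excluded by the Tits alternative \cite{Tits} and the Milnor--Wolf theorem, and uniformity was proved by Eskin, Mozes and Oh \cite{EMO}. For abstract groups both statements fail. Grigorchuk \cite{Gri84} found groups of intermediate growth, and Wilson \cite{Wilson} found groups of non-uniform exponential growth; see \cite{Nek,BE15,SS} for later work on the second phenomenon.

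A standing theme in the study of group actions is to decide which properties of linear groups survive in the diffeomorphism group of a compact manifold $M$. For growth there are two problems.

\begin{prob}\label{prob-milnor}
Does every finitely generated subgroup of $\Diff^\infty(M)$ have either polynomial or exponential growth?
\end{prob}

\begin{prob}\label{prob-fisher}
If a finitely generated subgroup of $\Diff^\infty(M)$ has exponential growth, must the growth be uniform?
\end{prob}

The first asks whether the \emph{Milnor alternative} holds, in the terminology of \cite{Navas14}. The second is posed in Fisher's survey of the Zimmer program \cite[Section~13]{Fisher}.

The closest earlier results concern dimension one. Grigorchuk \cite{Gri85} constructed a torsion-free group of intermediate growth, and Grigorchuk and Mach\`{\i} \cite{GM} showed that it acts faithfully by homeomorphisms of the line. Navas \cite{Navas08} realized it by $C^1$-diffeomorphisms of the interval. In the same paper he proved that no group of $C^{1+\theta}$-diffeomorphisms of the interval, $\theta>0$, has intermediate growth. We know of no earlier example of intermediate growth in class $C^2$ on any compact manifold. The original groups of Grigorchuk and Wilson cannot serve: they contain elementary abelian $2$-groups of unbounded rank, and so act faithfully on no compact manifold \cite{MannSu}. The Tits alternative itself fails for smooth actions, because of Thompson's group $F$ \cite{GS}, but that group has exponential growth.

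In this paper we show that both problems have a negative answer on every manifold of dimension at least two, even among diffeomorphisms which preserve a volume form or a symplectic form.

The method comes from the work of Clark and Hurder \cite{CH} on embedding solenoids in foliations. In terms of holonomy, they construct actions of $\mZ^k$ on a disk by a sequence of ``plugs''. At each stage the group permutes finitely many small disks, and the stabilizer of a disk acts trivially on it. The plug deforms this trivial action to a rotation action with finite image, cut off near the boundary, and this produces the next family of disks. The limit is smooth if the angles of rotation are tiny compared with the radii already chosen. Clark and Hurder arrange this by passing to very deep subgroups of finite index.

Our starting point is that such a plug does not need the acting group to be abelian. It needs only a homomorphism from the stabilizer to $\mZ$. Moreover, if the aim is a faithful action and not a prescribed solenoid, then passing to deeper subgroups costs nothing. The groups which can be treated in this way are those satisfying Agol's RFRS condition. We show that this class contains groups of intermediate growth, and we construct groups of non-uniform exponential growth within it.

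\section{Main Theorems}\label{sec-results}

Fix $q\geq 2$, and let $\mD^q\subset\mR^q$ be the closed unit ball. Let $\cD_q$ be the group of $C^\infty$-diffeomorphisms of $\mR^q$ which are supported in $\mD^q$, preserve the volume, and preserve the standard symplectic form when $q$ is even. By rescaling into a suitable chart, $\cD_q$ embeds in $\Diff^\infty(M)$ for every $q$-manifold $M$. If a volume form or a symplectic form on $M$ is given, the chart can be chosen so that the image preserves it. It is therefore enough to state the results for $\cD_q$.

Let $\eta\approx 0.8105$ be the real root of $\eta^3+\eta^2+\eta=2$, and put $\alpha=\log 2/\log(2/\eta)\approx 0.7674$.

\begin{thm}\label{thm-intermediate}
The group $\cD_q$ has finitely generated subgroups of intermediate growth. More precisely:
\begin{enumerate}
\item there is one with four generators and growth function $\exp(R^{\alpha+o(1)})$;
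\item for every positive function $\phi$ with $\phi(R)^{1/R}\to 1$, there is one whose growth function exceeds $\phi(R)$ for infinitely many $R$.
\end{enumerate}
\end{thm}

By the theorem of Navas, the assumption $q\geq 2$ is necessary.

\begin{thm}\label{thm-nonuniform}
The group $\cD_q$ has a subgroup $\G$ of exponential growth, with generating sets $S_1,S_2,\ldots$ of six elements each, such that $\omega(\G,S_j)\to 1$. One can take $\G$ to be amenable, or to contain a non-abelian free group.
\end{thm}

Both results use a general embedding theorem, whose hypothesis is as follows.

\begin{defn}\label{def-rfrs}
A \emph{cyclic chain} in a group $\G$ is a finite or infinite sequence $\G=\G_0\supset\G_1\supset\cdots$ in which
$$\G_{\ell+1}=\chi_\ell^{-1}(d_\ell\mZ)$$
for some homomorphism $\chi_\ell\colon\G_\ell\to\mZ$ and some integer $d_\ell\geq 1$. A subgroup is \emph{accessible} if it occurs in a cyclic chain. The group $\G$ is \emph{RFRS} if the intersection of its accessible subgroups is trivial.
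\end{defn}

For finitely generated groups this is a reformulation of the condition ``residually finite rationally solvable'' of Agol \cite{Agol}. Only the form above is used here. Recall also that an action on a compact metric space is \emph{distal} if $\inf_{g}d(gy,gz)>0$ whenever $y\neq z$.

\begin{thm}\label{thm-embed}
Let $\G$ be a countable RFRS group. Let a finite set $S\subset\G$, an integer $r\geq 0$ and $\varepsilon>0$ be given. Then there is an injective homomorphism $\rho\colon\G\to\cD_q$ such that:
\begin{enumerate}
\item $\|\rho(g)-\mathrm{Id}\|_{C^r}\leq\varepsilon$ for all $g\in S$;
\item the action on $\mD^q$ is distal;
\item the points with finite orbit are dense in $\mD^q$.
\end{enumerate}
\end{thm}

Embeddings of right-angled Artin groups in groups of symplectic diffeomorphisms were obtained by different methods by Kapovich \cite{Kap} and by Kim and Koberda \cite{KK}. Those groups are linear, so their subgroups cannot be used for Theorems~\ref{thm-intermediate} and \ref{thm-nonuniform}.

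In dimension two, the hypothesis of Theorem~\ref{thm-embed} cannot be weakened.

\begin{thm}\label{thm-converse}
A countable group is RFRS if and only if it is isomorphic to a subgroup of $\cD_2$ which acts distally on $\mD^2$, with a dense set of points of finite orbit.
\end{thm}

Finally, many groups can be realized after an abelian extension.

\begin{thm}\label{thm-extension}
Let $Q$ be a finitely generated group whose finite solvable quotients separate its elements. Then $Q$ is the quotient of a finitely generated subgroup of $\cD_q$ by an abelian normal subgroup.
\end{thm}

\begin{cor}\label{cor-vN}
The group $\cD_q$ has a finitely generated non-amenable subgroup which contains no non-abelian free group.
\end{cor}

This may be compared with Monod's examples \cite{Monod}, which are groups of piecewise projective homeomorphisms of the line.

Section~\ref{sec-chains} collects the algebra of cyclic chains. Section~\ref{sec-plug} constructs the plug, and Section~\ref{sec-limit} iterates it to prove Theorems~\ref{thm-embed} and \ref{thm-extension} and Corollary~\ref{cor-vN}. Section~\ref{sec-orbits} gives a counting estimate for the Grigorchuk group. It is applied in Sections~\ref{sec-intermediate} and \ref{sec-nonuniform} to prove Theorems~\ref{thm-intermediate} and \ref{thm-nonuniform}. Theorem~\ref{thm-converse}, on which nothing else depends, is proved in Section~\ref{sec-converse}. Section~\ref{sec-remarks} lists some open questions.

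\section{Cyclic chains}\label{sec-chains}

\begin{lemma}\label{lem-closure}
Accessible subgroups and RFRS groups have the following properties.
\begin{enumerate}
\item The preimage of an accessible subgroup under a homomorphism is accessible. An accessible subgroup of an accessible subgroup is accessible. Conjugates, finite intersections and normal cores of accessible subgroups are accessible.
\item Subgroups and arbitrary direct products of RFRS groups are RFRS. A group with an accessible RFRS subgroup is RFRS.
\item A countable RFRS group has an infinite cyclic chain with trivial intersection.
\end{enumerate}
\end{lemma}

\begin{proof}
Cyclic chains can be pulled back and concatenated, which gives the first two assertions of (1). A conjugate is a preimage under an inner automorphism, and $H\cap H'$ is the preimage of $H'$ under the inclusion of $H$. An accessible subgroup has finite index, so its normal core is a finite intersection of conjugates. Part (2) follows from the first two assertions of (1).

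For (3), list the non-trivial elements as $g_1,g_2,\ldots$. Given a finite chain ending at $H$, choose an accessible $H'$ with $g_j\notin H'$, and prolong the chain to $H\cap H'$. Do this for each $j$ in turn.
\end{proof}

Clearly $\mZ$ is RFRS. A free group of finite rank is RFRS: it is residually a finite $2$-group, and every homomorphism from one of its subgroups to $\mZ/2$ lifts to $\mZ$. The wreath product $\mZ\wr\mZ$ is also RFRS. Indeed, its elements are separated by the quotients $\mZ^n\rtimes\mZ$, where $\mZ$ permutes the coordinates cyclically, and these have the accessible subgroups $\mZ^n\times n\mZ$.

The next observation is known; compare \cite{OS}.

\begin{lemma}\label{lem-quotients}
A finitely generated RFRS group $A$ has quotients $A_1,A_2,\ldots$ which are virtually abelian and RFRS, such that $A\to\prod_nA_n$ is injective.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-closure} there are accessible normal subgroups $H_n\subset A$ with trivial intersection. Let $N_n\subset H_n$ be the intersection of the kernels of all homomorphisms $H_n\to\mZ$. Then $N_n$ is normal in $A$, and $H_n/N_n$ is free abelian of finite rank. Put $A_n=A/N_n$. The homomorphisms in a cyclic chain from $A$ to $H_n$ are defined on $H_n$, so they vanish on $N_n$. The chain therefore descends to $A_n$. Thus $H_n/N_n$ is accessible in $A_n$, and $A_n$ is RFRS.
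\end{proof}

\begin{lemma}\label{lem-extension}
A group $Q$ as in Theorem~\ref{thm-extension} is the quotient of a finitely generated RFRS group by an abelian normal subgroup.
\end{lemma}

\begin{proof}
By hypothesis there is a chain $Q=Q_0\supset Q_1\supset\cdots$ with trivial intersection, in which $Q_{\ell+1}$ is normal in $Q_\ell$ with finite cyclic quotient $\mZ/d_\ell$. Write $Q=F/J$ with $F$ free of finite rank, and let $F_\ell$ be the preimage of $Q_\ell$. Since $F_\ell$ is free, the map $F_\ell\to\mZ/d_\ell$ lifts to $\chi_\ell\colon F_\ell\to\mZ$.

Let $J'$ be the intersection of all conjugates of all the groups $\ker\chi_\ell$. Then $[J,J]\subset J'\subset J$, so $F/J'\to Q$ has abelian kernel. The $\chi_\ell$ descend to $F_\ell/J'$. Hence the groups $\chi_\ell^{-1}(m\mZ)/J'$, for $m\geq 1$, and their conjugates are accessible in $F/J'$. Their intersection is trivial.
\end{proof}

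\section{Constructing the plug}\label{sec-plug}

Write $\mR^q$ as $\mC^k$ or $\mC^k\times\mR$. For $s\in\mR$, let $U_s$ be the rotation which multiplies the factor $\mC^k$ by $e^{2\pi is}$. A \emph{motion} will mean a map $z\mapsto U_sz+c$. The motions form a group of isometries.

Fix a smooth function $\mu\colon[0,\infty)\to[0,1]$ which equals $1$ on $[0,1/2]$, vanishes on $[3/4,\infty)$, and decreases strictly in between. For a closed ball $D\subset\mD^q$ with center $c$ and radius $\delta$, define the \emph{twists}
\begin{equation}\label{eq-twist}
\tau^D_s(z)=c+U_{s\mu(|z-c|/\delta)}(z-c),\qquad s\in\mR.
\end{equation}
These are the standard deformations of \cite[Section~5]{CH}. They form a smooth flow supported in $D$, which rotates every sphere about $c$. When $q$ is even, it is the Hamiltonian flow of a function of $|z-c|^2$. Thus $\tau^D_s\in\cD_q$. On the \emph{core} $\{|z-c|\leq\delta/2\}$ of $D$, each twist is a motion. If $f\in\cD_q$ restricts to a motion on $D$, then
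\begin{equation}\label{eq-conj}
f\circ\tau^D_s=\tau^{f(D)}_s\circ f .
\end{equation}

\begin{defn}\label{def-stage}
A \emph{stage} for a group $\G$ is a triple $(\rho,H,D)$, consisting of a homomorphism $\rho\colon\G\to\cD_q$, a subgroup $H$ of finite index, and a closed ball $D\subset\mD^q$, such that:
\begin{enumerate}
\item $\rho(g)$ restricts to a motion on $D$, for all $g\in\G$;
\item $\rho(g)$ restricts to the identity on $D$, for $g\in H$;
\item $\rho(g)D\cap D=\emptyset$, for $g\notin H$.
\end{enumerate}
\end{defn}

For $x=gH\in\G/H$, put $D_x=\rho(g)D$. We call these the \emph{balls of the stage}. They are well defined and pairwise disjoint, and each $\rho(g)$ carries $D_x$ to $D_{gx}$ by a motion.

\begin{prop}\label{prop-plug}
Let $(\rho,H,D)$ be a stage and $\chi\colon H\to\mZ$ a homomorphism. For each integer $m\geq 1$ there is a stage $(\rho',H',D')$ with $H'=\chi^{-1}(m\mZ)$, such that:
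\begin{enumerate}
\item $\rho(g)^{-1}\rho'(g)$ is a product of twists $\tau^{D_x}_{j/m}$, with $x\in\G/H$ and $j\in\mZ$;
\item every ball of the new stage lies in the core of some $D_x$;
\item for each $g\in\G$ and each $r$, we have $\|\rho'(g)-\rho(g)\|_{C^r}\to 0$ as $m\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a representative $t_x$ of each coset $x$, with $t_H=1$. Set $\kappa(g,x)=\chi(t_{gx}^{-1}\,g\,t_x)$. Then
$$\kappa(gh,x)=\kappa(g,hx)+\kappa(h,x),\qquad\text{and}\qquad\kappa(g,H)=\chi(g)\ \text{ for } g\in H.$$
Define
\begin{equation}\label{eq-plug}
\rho'(g)=\rho(g)\circ\prod_{x\in\G/H}\tau^{D_x}_{\kappa(g,x)/m}.
\end{equation}
The factors in the product have disjoint supports, so they commute. By (\ref{eq-conj}) we have $\tau^{D_{hx}}_s\rho(h)=\rho(h)\tau^{D_x}_s$. Hence
$$\rho'(g)\rho'(h)=\rho(gh)\circ\prod_{x}\tau^{D_x}_{(\kappa(g,hx)+\kappa(h,x))/m}=\rho'(gh).$$
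So $\rho'$ is a homomorphism satisfying (1). The finitely many balls $D_x$ and integers $\kappa(g,x)$ do not depend on $m$, and $\tau^{D_x}_s\to\mathrm{Id}$ in every $C^r$-norm as $s\to 0$. This gives (3).

Let $c$ and $\delta$ be the center and radius of $D$. The point $c+(\delta/4,0,\ldots,0)$ has distinct images under the $m$ maps $\tau^D_{j/m}$, $0\leq j<m$. Let $D'$ be a closed ball about this point, so small that it lies in the core of $D$ and its $m$ images are disjoint.

On $D'$ we have $\rho'(g)=\rho(g)\circ\tau^D_{\kappa(g,H)/m}$. This is a motion, with image in the core of $D_{gH}$, which proves (2). If $g\notin H$, the image misses $D$. If $g\in H$, the motion is the rotation $U_{\chi(g)/m}$ about $c$. This rotation is the identity when $g\in H'$, and moves $D'$ off itself otherwise. Thus $(\rho',H',D')$ is a stage.
\end{proof}

\section{The limit action}\label{sec-limit}

\begin{proof}[Proof of Theorem~\ref{thm-embed}]
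By Lemma~\ref{lem-closure}, choose a cyclic chain $(\G_\ell,\chi_\ell,d_\ell)$ with trivial intersection. Choose finite sets $S=S_0\subset S_1\subset\cdots$ with union $\G$.

We construct stages $(\rho_\ell,H_\ell,D_\ell)$ with $H_\ell\subset\G_\ell$. Let $\rho_0$ be trivial, $H_0=\G$ and $D_0=\mD^q$. Given stage $\ell$, apply Proposition~\ref{prop-plug} to the restriction of $\chi_\ell$ to $H_\ell$. Take $m=m_\ell$ to be a multiple of $d_\ell$, so that $H_{\ell+1}\subset\G_{\ell+1}$. Take it so large that
\begin{equation}\label{eq-cauchy}
\|\rho_{\ell+1}(g)-\rho_\ell(g)\|_{C^{r+\ell}}\leq 2^{-\ell-1}\varepsilon\qquad\text{for all } g\in S_\ell .
\end{equation}
As in \cite{CH}, the order of the choices matters: the radius of $D_\ell$ is fixed before $m_\ell$, and the radius of $D_{\ell+1}$ after it.

By (\ref{eq-cauchy}), for each $g$ the maps $\rho_\ell(g)$ converge with all derivatives to a smooth map $\rho(g)$. The identities $\rho(gh)=\rho(g)\rho(h)$ and $\rho(1)=\mathrm{Id}$ hold in the limit. Hence $\rho(g)$ is a diffeomorphism, and $\rho$ is a homomorphism to $\cD_q$ satisfying (1).

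Let $\mK_\ell$ be the union of the balls of stage $\ell$. These sets decrease, and the radii of the balls tend to zero. Each twist used after stage $\ell$ is supported inside a single ball of stage $\ell$. It follows that
\begin{equation}\label{eq-stable}
\rho(g)=\rho_\ell(g)\ \text{ off } \mK_\ell,\qquad \rho(g)D\subset\rho_\ell(g)D\ \text{ for each ball $D$ of stage $\ell$}.
\end{equation}
If $g\neq 1$, then $g\notin H_\ell$ for some $\ell$, and so $\rho(g)$ moves $D_\ell$ off itself. Thus $\rho$ is injective.

For (2), let $y\neq z$ be points of $\mD^q$. Let $\ell$ be the last stage at which they lie in a common ball $D$. Let $Y$ be the ball of stage $\ell+1$ containing $y$ if there is one, and let $Y=\{y\}$ otherwise. Define $Z$ in the same way. Then $Y$ and $Z$ are disjoint compact subsets of $D$. By (\ref{eq-stable}), $\rho(g)y\in\rho_{\ell+1}(g)Y$ and $\rho(g)z\in\rho_{\ell+1}(g)Z$. On $D$, the map $\rho_{\ell+1}(g)$ is a twist followed by an isometry. So it suffices to bound the distance between $\tau^D_sY$ and $\tau^D_sZ$ from below, uniformly in $s$.

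If $Y\cup Z$ lies in the core of $D$, or on one sphere concentric with $D$, this distance is constant. Otherwise one of the two sets is a point outside the core, and the other misses the concentric sphere through that point. Twists preserve the distance to the center, so the bound holds in this case too.

For (3), let $D$ be a ball of stage $\ell$, with center $c$ and radius $\delta$. A conjugate of $H_\ell$ acts on $D\setminus\mK_{\ell+1}$ by twists $\tau^D_{j/m_\ell}$. Hence a point $y$ of this set has finite orbit whenever $\mu(|y-c|/\delta)$ is rational. Such points are dense in $D\setminus\mK_{\ell+1}$. The remaining set $\bigcap_\ell\mK_\ell$ is compact and totally disconnected, hence nowhere dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-extension} and Corollary~\ref{cor-vN}]
The theorem follows from Lemma~\ref{lem-extension} and Theorem~\ref{thm-embed}.

Ershov \cite{Ershov} proved that for large primes $p$ there is a finitely generated, residually finite, non-amenable group $Q$ in which every element has $p$-power order. Its finite quotients are $p$-groups, so the theorem applies. The resulting subgroup of $\cD_q$ maps onto $Q$, and so is not amenable. A non-abelian free subgroup would meet the abelian kernel trivially. It would then embed in the torsion group $Q$, which is impossible.
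\end{proof}

\section{Counting in the Grigorchuk group}\label{sec-orbits}

Let $T$ be the rooted tree of finite words in $\{0,1\}$. Write $T_n$ for the words of length $n$, and $\partial T$ for the Cantor set of infinite words. The \emph{sections} of $g\in\Aut(T)$ are defined by $g(iu)=g(i)\,g|_i(u)$ for $i\in\{0,1\}$. They satisfy $(gh)|_i=g|_{h(i)}\,h|_i$.

The first Grigorchuk group $G$ is generated by four involutions. The generator $a$ changes the first letter and has trivial sections. The generators $b,c,d$ fix the first letter, and
$$(b|_0,b|_1)=(a,c),\qquad(c|_0,c|_1)=(a,d),\qquad(d|_0,d|_1)=(1,b).$$
The set $V=\{1,b,c,d\}$ is a Klein four-group, and $G$ is transitive on every $T_n$ \cite{Gri84}. In particular, every orbit in $\partial T$ is dense.

Put $\Sigma=\{1,a,b,c,d\}$ and $\xi=111\cdots\in\partial T$. The group $V$ fixes $\xi$, and sends a point $1^n0u$ either to itself or to $1^n0\,a(u)$. So each point of $\partial T$ is moved by the generators to at most two other points. The orbit graphs therefore have valence at most two, and
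\begin{equation}\label{eq-line}
\#(\Sigma^Rx)\leq 2R+1\qquad\text{for all } x\in\partial T.
\end{equation}

A \emph{path of length $R$} is a sequence $1=g_0,g_1,\ldots,g_R$ in $G$ with $g_j\in g_{j-1}\Sigma$. For $x=\xi$, the next lemma is the estimate of Bartholdi and Erschler \cite{BE12} for inverted orbits. We need it uniformly in $x$, so we include a proof. It uses their recursion and the weights of Bartholdi \cite{Bar}.

\begin{lemma}\label{lem-inverted}
For every path of length $R\geq 1$ and every $x\in\partial T$, the set $\{g_0x,\ldots,g_Rx\}$ has at most $70R^\alpha$ elements.
\end{lemma}

\begin{proof}
Define weights by $w(1)=0$ and
$$w(a)=1-\eta^3,\qquad w(b)=\eta^3,\qquad w(c)=1-\eta^2,\qquad w(d)=1-\eta.$$
These four numbers lie between $1/6$ and $1$. The equation for $\eta$ gives $w(b)=w(c)+w(d)$, so $w(st)\leq w(s)+w(t)$ for $s,t\in V$. It also gives
\begin{equation}\label{eq-weights}
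w(s|_0)+w(s|_1)=\eta\,\big(w(a)+w(s)\big)\qquad\text{for } s\in\{b,c,d\}.
\end{equation}
Give the edge $\{g,gs\}$ of the Cayley graph of $G$ the weight $w(s)$. By a \emph{graph} we mean a finite, non-empty, connected subgraph $Y$ of the Cayley graph. Its total weight is $w(Y)$, and in products $Y$ stands for its set of vertices. Write $x=x_1x'$ with $x_1\in\{0,1\}$. We claim that for every graph $Y$ there are graphs $Y_0,Y_1$ with
\begin{equation}\label{eq-recursion}
w(Y_0)+w(Y_1)\leq\eta\,w(Y),\qquad\#(Y\Sigma x)\leq\#(Y_0\Sigma x')+\#(Y_1\Sigma x').
\end{equation}

Among the graphs $Y'$ with $w(Y')\leq w(Y)$ and $Y\subset Y'V$, choose one with the fewest vertices. We may assume it is a tree. Suppose that it has more than one vertex, and that some vertex $g$ lies on no $a$-edge of $Y'$. Then $g$ has one, two or three neighbors in $Y'$, all in $gV$. Delete $g$. If there were two neighbors $gs$ and $gt$, join them by the edge labelled $st$. If there were three, join $gb$ to $gc$ and to $gd$, by the edges labelled $d$ and $c$. The result is a graph with fewer vertices, no larger weight, and the same set $Y'V$. This is a contradiction.

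Thus $Y'$ is a single vertex, or it has $2p$ vertices, $p$ edges labelled $a$, and $p-1$ other edges. In both cases at least half of its edges are labelled $a$.

For $i\in\{0,1\}$, define $\pi_i\colon G\to G$ by $\pi_i(g)=g|_{g^{-1}(i)}$. Then
$$\pi_i(ga)=\pi_i(g),\qquad\pi_i(gs)=\pi_i(g)\,s|_{g^{-1}(i)}\quad\text{for } s\in V.$$
So $\pi_i$ maps $Y'$ onto a graph $Y_i$. The $a$-edges are collapsed. An edge labelled $s\neq a$ contributes at most $w(s|_0)+w(s|_1)$ to $w(Y_0)+w(Y_1)$. The first inequality in (\ref{eq-recursion}) now follows from (\ref{eq-weights}).

Every point of $Y\Sigma x$ has the form $ghx$, with $g\in Y'$ and $h\in V\Sigma=V\cup Va$. The sections of $h$ lie in $\Sigma$. If $i$ is the first letter of $ghx$, then the rest of this word is $\pi_i(g)\,h|_{x_1}x'$, which belongs to $Y_i\Sigma x'$. This proves the second inequality.

Now let $Y$ be the graph traced by the path, so that $w(Y)\leq R$. Applying (\ref{eq-recursion}) $j$ times gives $2^j$ graphs of total weight at most $\eta^jR$. A graph of weight $W$ has at most $1+6W$ vertices. Therefore
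$$\#(Yx)\leq\#(Y\Sigma x)\leq 5\,(2^j+6\eta^jR).$$
Take the least $j\geq 0$ with $(2/\eta)^j\geq R$. Then $\eta^jR\leq 2^j\leq 2R^\alpha$, and the lemma follows.
\end{proof}

Let $\cL(x,R)$ be the set of all functions $\partial T\to\mZ$ of the form $\sum_{j=1}^Re_j\,\delta_{g_jx}$. Here $(g_j)$ is any path of length $R$, each $e_j\in\{0,1,-1\}$, and $\delta_y$ is the indicator function of the point $y$.

\begin{cor}\label{cor-count}
For all $x\in\partial T$ and $R\geq 1$,
$$\#\cL(x,R)\leq\Lambda(R),\qquad\text{where }\ \Lambda(R)=(2R+1)^{140R^\alpha}.$$
\end{cor}

\begin{proof}
By Lemma~\ref{lem-inverted}, each such function is a sum of $\lfloor 70R^\alpha\rfloor$ terms $n\,\delta_y$, with $|n|\leq R$ and $y\in\Sigma^Rx$. By (\ref{eq-line}) there are at most $(2R+1)^2$ choices for each term.
\end{proof}

Since $\alpha<1$, we have $\Lambda(R)^{1/R}\to 1$.

\section{Intermediate growth}\label{sec-intermediate}

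The group $G$ has torsion, so it is not RFRS. Following Grigorchuk \cite{Gri85}, we replace each exchange of two branches of $T$ by an element of infinite order.

For $g\in\Aut(T)$, define $\sigma_g\colon T\to\mZ/2$ by
$$g(ui)=g(u)\,\big(i+\sigma_g(g(u))\big),\qquad u\in T,\ i\in\{0,1\}.$$
The function $\sigma_g$ determines $g$. Let $\Aut(T)$ act on functions by $(g\cdot f)(u)=f(g^{-1}u)$. Then $\sigma_{gh}=\sigma_g+g\cdot\sigma_h$. Hence
$$\cW=\{(f,g)\in\mZ^T\rtimes\Aut(T)\mid f\equiv\sigma_g\bmod 2\}$$
is a group, whose elements are determined by their first coordinates. Let $\cW_n$ be the subgroup of pairs $(f,g)$ for which $g$ fixes $T_n$ pointwise.

\begin{lemma}\label{lem-W}
Each $\cW_n$ is accessible in $\cW$, and $\cW$ is RFRS.
\end{lemma}

\begin{proof}
For $u\in T_n$, the map $\chi_u(f,g)=f(u)$ is a homomorphism $\cW_n\to\mZ$. We have $\cW_0=\cW$ and $\cW_{n+1}=\bigcap_{u\in T_n}\chi_u^{-1}(2\mZ)$. By Lemma~\ref{lem-closure} and induction, every $\cW_n$ is accessible. So are all the groups $\chi_u^{-1}(m\mZ)$, and their intersection is trivial.
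\end{proof}

For $s\in\{a,b,c,d\}$, let $f_s$ be the lift of $\sigma_s$ with values in $\{0,1\}$, and set $\tilde s=(f_s,s)$. Define
$$\wtG=\langle\tilde a,\tilde b,\tilde c,\tilde d\rangle\subset\cW .$$
This is a description of the torsion-free group of \cite{Gri85,GM}, whose intermediate growth is known. We need the following explicit bound.

\begin{prop}\label{prop-growthG}
The growth function of $\wtG$ for these generators is at most $\Lambda(R)^4$.
\end{prop}

\begin{proof}
The function $f_a$ is supported at the root, and $f_b,f_c,f_d$ are supported on the vertices $1^n0$. In particular $s\cdot f_s=f_s$, so $\tilde s^{-1}=(-f_s,s)$. Also, $g(1^n0)$ is the sibling of $g(1^{n+1})$. Hence for each of the four generators $s$, the function $g\cdot f_s$ depends only on the point $g\xi$.

Consider a word $\tilde s_1^{\,e_1}\cdots\tilde s_R^{\,e_R}$ with $e_j\in\{0,1,-1\}$. The elements $g_j=s_1^{e_1}\cdots s_j^{e_j}$ form a path, and the first coordinate of the word is $\sum_je_j\,g_j\cdot f_{s_j}$. It is determined by the four functions
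$$\sum_{j\,:\,s_j=s}e_j\,\delta_{g_j\xi}\ \in\ \cL(\xi,R),\qquad s\in\{a,b,c,d\}.$$
Now apply Corollary~\ref{cor-count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-intermediate}(1)]
By Lemma~\ref{lem-W} and Theorem~\ref{thm-embed}, the group $\wtG$ embeds in $\cD_q$. It maps onto $G$, so its growth function lies between $v_G$ and $\Lambda^4$. Grigorchuk \cite{Gri84} proved that $v_G$ is superpolynomial, so $\wtG$ has intermediate growth. Erschler and Zheng \cite{EZ} proved that $\log\log v_G(R)/\log R\to\alpha$, which gives the stated exponent.
\end{proof}

There is an evident action of $\wtG$ by homeomorphisms of the disk, in which the generators perform half-turns on a binary system of nested disks; compare the mapping classes used by Allcock \cite{Allcock}. Half-turns do not become $C^1$-small as the disks shrink. The smooth action above uses a different and much more rapidly branching tree, formed by the cosets of the subgroups $H_\ell$.

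\section{Non-uniform exponential growth}\label{sec-nonuniform}

Bartholdi and Erschler \cite{BE15} obtained non-uniform exponential growth in permutational wreath products of a group $A$ with $G$. Their idea is to place the generators of $A$ at distant points of an orbit, so that they commute in all short words. These wreath products are not residually finite when $A$ is non-abelian, so Theorem~\ref{thm-embed} does not apply to them. We use instead the finite levels of $T$, and put a virtually abelian quotient of $A$ on each level. A related use of finite groups along the levels appears in the work of Kassabov and Pak \cite{KP}.

Let $A$ be an RFRS group with generators $t_1,\ldots,t_k$, and let $A_n$ be the quotients given by Lemma~\ref{lem-quotients}. Let $P_n$ be the group of all functions $T_n\to A_n$. The group $\wtG$ acts on $P_n$ through the action of $G$ on $T_n$. Set
$$E=\Big(\prod_{n\geq 1}P_n\Big)\rtimes\wtG .$$

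\begin{lemma}\label{lem-E}
The group $E$ is RFRS.
\end{lemma}

\begin{proof}
It embeds in $\prod_n(P_n\rtimes\wtG)$. By Lemma~\ref{lem-W}, the subgroup $P_n\times(\wtG\cap\cW_n)$ is accessible in $P_n\rtimes\wtG$. This subgroup is a direct product of RFRS groups. The claim follows from Lemma~\ref{lem-closure}(2).
\end{proof}

For $x\in\partial T$, define $\iota_x\colon A\to\prod_nP_n$ as follows. The $n$-th component of $\iota_x(t)$ takes the image of $t$ in $A_n$ as its value at the length $n$ prefix of $x$, and is trivial elsewhere. Then $\iota_x$ is an injective homomorphism. If $\tilde g\in\wtG$ projects to $g\in G$, then
\begin{equation}\label{eq-move}
\tilde g\,\iota_x(t)\,\tilde g^{-1}=\iota_{gx}(t).
\end{equation}
For $\bx=(x_1,\ldots,x_k)\in(\partial T)^k$, let $\G_\bx\subset E$ be generated by
$$S_\bx=\{\tilde a,\tilde b,\tilde c,\tilde d,\ \iota_{x_1}(t_1),\ldots,\iota_{x_k}(t_k)\}.$$
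By (\ref{eq-move}), the group $\G_\bx$ depends only on the orbits $Gx_1,\ldots,Gx_k$. By Lemma~\ref{lem-E} and Theorem~\ref{thm-embed}, it embeds in $\cD_q$.

\begin{prop}\label{prop-rate}
If the sets $\Sigma^Rx_1,\ldots,\Sigma^Rx_k$ are pairwise disjoint, then
$$\omega(\G_\bx,S_\bx)\leq\Lambda(R)^{(k+4)/R}.$$
\end{prop}

\begin{proof}
Choose $N$ so that distinct points of the finite set $\bigcup_i\Sigma^Rx_i$ have distinct prefixes of length $N$. Let $G_N$ be the finite group of permutations of $T_N$ induced by $G$. The group $E$ embeds in the product of its two quotients
$$E^-=\Big(\prod_{n<N}P_n\Big)\rtimes G_N,\qquad E^+=\Big(\prod_{n\geq N}P_n\Big)\rtimes\wtG .$$
Let $v^-$ and $v^+$ be the growth functions of the images of $(\G_\bx,S_\bx)$ in these groups, so that $v_{\G_\bx,S_\bx}\leq v^-v^+$. As $E^-$ is virtually abelian, $v^-$ is bounded by a polynomial. Applying (\ref{eq-rate}) to $v^+$, we obtain
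$$\omega(\G_\bx,S_\bx)\leq\lim_{L\to\infty}v^+(L)^{1/L}\leq v^+(R)^{1/R}.$$

It remains to bound $v^+(R)$. Take a word of length at most $R$ in $S_\bx^{\pm1}$, and pad it to length $R$ with trivial letters. The images $g_j\in G$ of its prefixes form a path. Use (\ref{eq-move}) to move all letters from $\wtG$ to the right. The word becomes
$$\Big(\prod_j\iota_{g_jx_{i(j)}}(t_{i(j)})^{e_j}\Big)\,\tilde g .$$
Here $\tilde g\in\wtG$ has length at most $R$, and $j$ runs over the positions which held a letter $\iota_{x_{i(j)}}(t_{i(j)})^{e_j}$.

Any two factors of this product commute in $E^+$. Indeed, if they are placed at the same point, then by hypothesis they have the same index $i$, and so are powers of one element. If they are placed at different points, then their supports in $T_n$ are disjoint for every $n\geq N$.

The image of the word in $E^+$ is therefore determined by $\tilde g$ and by the $k$ functions $\sum_{j\,:\,i(j)=i}e_j\,\delta_{g_jx_i}\in\cL(x_i,R)$. Proposition~\ref{prop-growthG} and Corollary~\ref{cor-count} give $v^+(R)\leq\Lambda(R)^{k+4}$.
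\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-nonuniform}]
Let $k=2$, and let $A$ be either $\mZ\wr\mZ$ or the free group of rank two. Put $\G=\G_{(\xi,\xi)}$. It contains $\iota_\xi(A)\cong A$, so it has exponential growth.

The orbit $G\xi$ is infinite, so for each $R$ we can choose $y_R\in G\xi\setminus\Sigma^{2R}\xi$. Then $S_{(\xi,y_R)}$ generates $\G$, and the sets $\Sigma^R\xi$ and $\Sigma^Ry_R$ are disjoint. By Proposition~\ref{prop-rate},
$$\omega(\G,S_{(\xi,y_R)})\leq\Lambda(R)^{6/R}\longrightarrow 1 .$$
If $A$ is free, then $\G$ contains a non-abelian free group. If $A=\mZ\wr\mZ$, then the kernel of $\G\to\wtG$ is metabelian. Since $\wtG$ has subexponential growth, $\G$ is then amenable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-intermediate}(2)]
Let $A$ be free of rank two. For $y\in\partial T$, let $v_y$ be the growth function of $\G_{(\xi,y)}$ with respect to $S_{(\xi,y)}$. If $y\in G\xi$, then $v_y$ is exponential. If $y\notin G\xi$, then Proposition~\ref{prop-rate} applies for every $R$, so the growth rate is $1$. In that case the growth is intermediate, because the group maps onto $G$.

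Two words which represent different elements of $\G_{(\xi,y)}$ already differ in $\wtG$ or in some $P_n$. Their components there depend only on a finite prefix of $y$. So for fixed $R$, the function $y\mapsto v_y(R)$ is lower semicontinuous. It follows that for each $L$ the set
$$O_L=\{y\in\partial T\mid v_y(R)>\phi(R)\text{ for some } R\geq L\}$$
is open. It contains the dense orbit $G\xi$. By Baire's theorem, $\bigcap_LO_L$ contains a point $y$ outside the countable set $G\xi$. The group $\G_{(\xi,y)}$ has the required properties.
\end{proof}

\section{The converse in dimension two}\label{sec-converse}

We use the following results.
\begin{enumerate}
\item[(a)] A distal homeomorphism of a compact metric space has zero topological entropy \cite{Parry}.
\item[(b)] A diffeomorphism of the disk has positive entropy if its mapping class relative to a finite invariant set has a pseudo-Anosov component; see \cite{Boyland}.
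\item[(c)] Let $B$ be a group of mapping classes of a surface of finite type with negative Euler characteristic. If no element of $B$ has a pseudo-Anosov component, then a subgroup of finite index in $B$ consists of products of Dehn twists along a fixed finite family of disjoint curves. This follows from the reduction theory of subgroups in \cite[Chapter~7]{Ivanov}.
\item[(d)] Braid groups are left-orderable \cite{Deh}, and a non-trivial, finitely generated, amenable, left-orderable group maps onto $\mZ$ \cite{Morris}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm-converse}]
One direction is Theorem~\ref{thm-embed}. For the other, let $\G\subset\cD_2$ act distally with a dense set of points of finite orbit, and let $1\neq g\in\G$. The points moved by $g$ form an open set, so $g$ acts non-trivially on some finite $\G$-orbit $O$ in the interior of $\mD^2$. Taking mapping classes relative to $O$ and to the boundary gives a homomorphism $\beta$ from $\G$ to a braid group, with $\beta(g)\neq 1$. By Lemma~\ref{lem-closure}(1), it is enough to show that $\beta(\G)$ is RFRS. By (a), (b) and (c), this group is finitely generated and virtually abelian.

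We show that every finitely generated virtually abelian subgroup $B$ of a braid group is RFRS. Let $B_0$ be a free abelian normal subgroup of finite index, and argue by induction on its rank. If $B\neq 1$, then (d) gives a surjection $\chi\colon B\to\mZ$. Choose $u\in B_0$ with $\chi(u)>0$, and set $z=\prod_{h\in B/B_0}huh^{-1}$. Then $z$ is central in $B$, and $m=\chi(z)$ is positive. Hence
$$\chi^{-1}(m\mZ)=\ker\chi\times\langle z\rangle .$$
This subgroup is accessible, and it is RFRS by induction. So $B$ is RFRS.
\end{proof}

\section{Remarks and Questions}\label{sec-remarks}

Our actions can be read in the setting of \cite{CH}. A group with $k$ generators is a quotient of the fundamental group of the closed orientable surface of genus $k$. Suspending the action of Theorem~\ref{thm-embed} gives a smooth distal foliation of codimension $q$ over that surface. If $\G$ is infinite, the set $\bigcap_\ell\mK_\ell\cong\varprojlim\G/H_\ell$ suspends to a solenoidal minimal set. In this way each group in Theorems~\ref{thm-intermediate} and \ref{thm-nonuniform} is the global holonomy group of a smooth foliated disk bundle of codimension two.

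The cut-off function $\mu$ is essential to the plug, so the method gives nothing in the analytic category.

\begin{quest}
Can a group of real analytic diffeomorphisms of a compact manifold have intermediate growth, or non-uniform exponential growth?
\end{quest}

The plug also needs rotations of finite order, and so does not address Problem~\ref{prob-fisher} in dimension one; see \cite{Navas14} for that case. In higher dimensions, our examples have many invariant open sets.

\begin{quest}
Does some group of intermediate growth act faithfully and smoothly on a closed connected manifold, either minimally or ergodically with respect to a volume form?
\end{quest}

Finally, Theorem~\ref{thm-converse} suggests that on the disk the RFRS condition may account for all examples of slow growth.

\begin{quest}
Is every finitely generated subgroup of $\cD_2$ of subexponential growth RFRS?
\end{quest}

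\end{document}
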